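\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{{\bf E}}
\newcommand{\prob}{{\bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\av}{av}

\title{An iterated logarithm threshold for\\ monotone specifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For regular monotone specifications (attractive $g$-functions), we
prove that variations of order $n^{-1/2}(\log\log n)^\alpha$ force
uniqueness of the Gibbs measure if and only if $\alpha<1/2$. In
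particular, uniqueness holds for variations $Cn^{-1/2}$, however
large $C$ is. The example at $\alpha=1/2$ answers a question of
Berger, Hoffman and Sidoravicius.
\end{abstract}

\section{Introduction}

Let $\cA$ be a finite, totally ordered alphabet. A {\it
specification}, or $g$-function, assigns a probability distribution
$g(y)$ on $\cA$ to each past $y=(y_{-1},y_{-2},\dots)$. It is {\it
regular} if there is $\rho>0$ such that every $g(y)$ gives every
letter mass at least $\rho$. It is {\it monotone}, or attractive, if
$g(y')$ stochastically dominates $g(y)$ whenever $y'\ge y$
coordinatewise. A {\it Gibbs measure} for $g$ is the law of a
stationary process $(x_t)_{t\in\Z}$ in which $x_0$ has conditional
law $g(x_{-1},x_{-2},\dots)$ given the past. The influence of the
remote past is measured by the variations
\[
\var_n(g)=\sup\{\|g(y)-g(y')\|_1:\ y_{-i}=y'_{-i}\text{ for }1\le i\le n\}.
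\]
A Gibbs measure exists as soon as $\var_n(g)\to0$. The classical
problem is to find the rate of decay that makes it unique.

The problem goes back to Doeblin and Fortet \cite{DF} and entered
ergodic theory through Keane \cite{keane}. For regular $g$, summable
variations give uniqueness \cite{DF,walters}, and Berbee
\cite{berbee} weakened this condition. Bramson and Kalikow \cite{bk}
showed that continuity alone is not enough. Johansson and \"Oberg
\cite{JO} proved uniqueness for variations in $\ell^2$, and Berger,
Hoffman and Sidoravicius \cite{bhs} gave a counterexample in $\ell^p$
for each $p>2$. The uniqueness condition was relaxed to
$\var_n(g)=o(n^{-1/2})$ by Johansson, \"Oberg and Pollicott
\cite{JOP}, and then to $\limsup\sqrt n\,\var_n(\log g)<2$ by Berger,
Conache, Johansson and \"Oberg \cite{BCJO}. The authors of
\cite{BCJO} conjecture that uniqueness fails beyond some finite
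constant.

Monotone specifications are the ferromagnets of this theory; see
Hulse \cite{hulse} and Gallo and Takahashi \cite{GT}. The
Bramson--Kalikow example is monotone, but its variations decay more
slowly than any power. The examples of \cite{bhs} are not monotone,
and that paper ends by asking whether a monotone example can have
variations in $\ell^p$ for some finite $p$. We answer this and locate
the threshold for the monotone class. It is not at $n^{-1/2}$, but at
the scale of the law of the iterated logarithm.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(i)] A regular monotone specification with
\begin{equation}\label{eq:hyp}
\var_n(g)=o\left(\sqrt{\frac{\log\log n}{n\,\log\log\log n}}\right)
\end{equation}
has a unique Gibbs measure.
\item[(ii)] There is a regular monotone specification on two letters
which has more than one Gibbs measure and satisfies
\[
\var_n(g)=O\left(\sqrt{\frac{\log\log n}{n}}\right).
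\]
\end{enumerate}
Hence $\var_n(g)=O(n^{-1/2}(\log\log n)^\alpha)$ implies uniqueness
for regular monotone specifications if and only if $\alpha<1/2$.
\end{thm}

Part (i) is the main contribution. It shows that no monotone example
can confirm the conjecture of \cite{BCJO}. It also covers the
one-sided Ising chain
\[
g(y)(\pm1)\ \propto\ \exp\Big(\pm\Big(h+\sum_kJ_ky_{-k}\Big)\Big),
\qquad 0\le J_k=O(k^{-3/2}),
\]
with no restriction on the size of the couplings. At this exponent,
both \cite{BCJO} and the Dobrushin condition of \cite{FM} need a
smallness assumption.

\medskip\noindent{\bf Remark.} Several ingredients have earlier
sources. Passing a sign from large scales to small ones is the
mechanism of \cite{bk,bhs}. The overflow rule in Section
\ref{sec:construct} resembles the recursion of Derrida and Retaux
\cite{DR}. The comparison with extreme pasts is standard
\cite{hulse}, and quadratic likelihood estimates on growing blocks
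are used in \cite{JOP,BCJO}. Those estimates couple two pasts for $n$
steps with probability $n^{-O(C^2)}$ when $\var_n\le C/\sqrt n$, which
is useful only for small $C$. The new point in Section
\ref{sec:uniq} is that, for increasing observables, most of this cost
need not be paid.

\section{Construction}\label{sec:construct}

The alphabet is $\{-1,+1\}$. For a large constant $D$, fixed in
Section \ref{sec:mult}, put
\[
n_k=10^{6k},\qquad a_k=D\sqrt{\frac{\log k}{n_k}},\qquad
M_kf(t)=\frac1{n_k}\sum_{i=1}^{n_k}f(t-i).
\]
Choose $K$ so that $\sum_{k\ge K}a_k\le1/2$ and
$\sum_{k\ge K}2k^{-2}\le1/4$. For $k\ge K$ we have
$0.001\le a_{k+1}/a_k\le0.002$.

The specification has levels $k\ge K$. Level $k$ averages what it
receives from below, keeps the part that fits in $[-a_k,a_k]$, and
sends the overflow up. Formally, for a sequence $x$, define functions
of $t$ by
\[
I_K=M_Kx,\qquad r_k=\max(-a_k,\min(I_k,a_k)),\qquad
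I_{k+1}=M_{k+1}(I_k-r_k).
\]
Let $b=\sum_{k\ge K}r_k$, and set
\[
g(x_{-1},x_{-2},\dots)(\pm1)=\frac{1\pm b(0)}2 .
\]

\subsection{Continuity and monotonicity}

\begin{lemma}\label{lem:cont}
The specification $g$ is regular, monotone and symmetric under
$x\mapsto-x$, and $\var_n(g)=O(\sqrt{\log\log n/n})$.
\end{lemma}

\begin{proof}
Regularity follows from $|b|\le1/2$. Both $r_k$ and $I_k-r_k$ are odd
nondecreasing functions of $I_k$, so by induction they are odd
nondecreasing functions of $x$. Finally, $r_k(0)$ depends only on the
last $2n_k$ letters. Hence $\var_n(g)\le2\sum_{k:2n_k>n}a_k$.
\end{proof}

\section{Multiple measures}\label{sec:mult}

Theorem \ref{thm:main}(ii) follows from Lemma \ref{lem:cont} and the
next lemma.

\begin{lemma}\label{lem:mult}
If $D$ is large enough, then $g$ has at least two Gibbs measures.
\end{lemma}

Write $\xi=x-b$ and $T_k=M_K\cdots M_k$. The operator $T_k$ averages
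over lags in $[1,2n_k]$, and its mean lag is at most $0.51n_k$. We
first show that, unless the noise $\xi$ is unusually negative, a
nearly full level fills the level below it.

\begin{lemma}\label{lem:down}
If $r_{k+1}\ge0.9a_{k+1}$ and $T_k\xi\ge-0.09a_{k+1}$ on
$[-n_{k+1},0]$, then $r_k\ge0.9a_k$ on $[-n_k,0]$.
\end{lemma}

\begin{proof}
Put $T=T_k$ and $a=a_{k+1}$. Unwinding the recursion gives
$I_k=Tx-\sum_{j<k}M_k\cdots M_{j+1}r_j$. Since $x=\xi+\sum_jr_j$,
\begin{equation}\label{eq:Ik}
I_k=Tr_k+T\Big(\xi+\sum_{j>k}r_j\Big)+e,\qquad
e=\sum_{K\le j<k}M_k\cdots M_{j+1}(T_j-1)r_j .
\end{equation}
If $P$ is a unimodal probability kernel on $\Z$, then $P$ and its
shift by $d\ge0$ are at $\ell^1$ distance at most $2d\max P$. So
$\|P(T_j-1)\|_1\le1.02\,n_j\max P$. Moreover
$\sum_{j<k}a_jn_j/n_k\le1.002a$. We apply this to $P=M_k$, and to
$P=M_k^4$, whose kernel is log-concave with maximum
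$(2n_k^2+1)/(3n_k^3)\le0.67/n_k$. The result is
\[
|e|\le1.03a,\qquad |T^3e|\le0.7a .
\]

Let $\chi=(1+T+T^2)e$ and $w=r_k-\chi$. Then $|\chi|\le3.1a$ and
$e-\chi=T^3e-T\chi$. Since $\sum_{j>k+1}a_j\le0.01a$, equation
\eqref{eq:Ik} gives, on $[-n_{k+1}+2n_k,0]$,
\[
I_k-\chi\ge Tw+(0.9-0.01-0.09-0.7)a=Tw+0.1a .
\]
Therefore $w\ge\min(Tw+0.1a,\ a_k-3.1a)$ on this interval. Also
$w\ge-a_k-3.1a$ everywhere. Induction on $i$ now yields
\[
w\ge\min(-a_k+0.1ia,\ a_k)-3.1a\quad\text{on }[-n_{k+1}+2in_k,0].
\]
Taking $i=20000$ gives $r_k\ge a_k-6.2a\ge0.9a_k$ on $[-n_k,0]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mult}]
Start the chain at time $-m$ from the past that is identically $+1$.
Then $\xi\ge\xi':=\xi\one_{[-m,\infty)}$, and $\xi'$ is a sequence of
martingale differences bounded by $2$. The condition on $T_k\xi$ in
Lemma \ref{lem:down} holds if the partial sums of $\xi'$ along
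$[-2n_{k+1},0]$ stay within $0.045a_{k+1}n_k$ of zero. By the maximal
form of Azuma's inequality, this fails with probability at most
$2\exp(-cD^2\log k)$, where $c>0$ is absolute. Fix $D$ with
$cD^2\ge2$. Then the condition holds for all $k\ge K$ with probability
at least $3/4$.

For all large $k$ we have $I_k\ge1/2-2m/n_k>a_k$, and so $r_k=a_k$, on
$[-n_k,0]$. Descending by Lemma \ref{lem:down}, we find that with
probability at least $3/4$, $r_k(0)\ge0.9a_k$ for every $k\ge K$. Thus
\[
\E x_0=\E b(0)\ge\Big(0.9\cdot\tfrac34-\tfrac14\Big)\sum_{k\ge K}a_k>0
\]
uniformly in $m$. Since $g$ is continuous, any weak limit point of the
time averages of the chain is a Gibbs measure. It has positive mean,
and its image under $x\mapsto-x$ is a second Gibbs measure.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

This section proves Theorem \ref{thm:main}(i). Its notation is
independent of Sections \ref{sec:construct} and \ref{sec:mult}.

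Here is the idea. Suppose there are two phases, and place a long
stretch of the low phase after the maximal past. The chain must
eventually return to the high phase. At time $t$ the remote past
pushes it up by at most about $C/\sqrt t$. One scale of such a push is
too weak to change the phase, so the effects of many scales must
accumulate. We show in Lemma \ref{lem:forget} that a monotone chain
cannot accumulate them: it forgets the push at one scale even while it
is being pushed at the next.

\subsection{Notation and parameters}

Let $\cA=\{0,\dots,q\}$, and identify the letter $i$ with the vector
in $\{0,1\}^q$ that has ones in exactly its first $i$ coordinates.
Products, minima, inequalities and indicators are taken
coordinatewise, and scalars stand for constant vectors. We write
$\br v$ for the average of the coordinates of $v$. (On a first reading
one may take $q=1$ and ignore these brackets.) The words increasing
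and decreasing are meant in the weak sense.

Let $p_t(x)$ be the mean vector of $g(x_{t-1},x_{t-2},\dots)$. It is
increasing in $x$. All our processes are driven by one sequence $U_t$
of independent uniform variables, with $\cF_t=\sigma(U_i:i<t)$. To
{\it use the mean $\beta$} at time $t$ is to take the letter
$\one\{U_t\le\beta\}$. The chain with {\it field} $f$ uses the means
$p_t+f_t$, where the $f_t$ are small deterministic numbers. This
coupling preserves order. Consequently, for such a chain, the
conditional expectation of an increasing function given $x_{<t}$ is
increasing in $x_{<t}$.

Write $\E_y$ for the chain without field started from the past $y$,
and $+$ and $-$ for the maximal and minimal pasts. As $t\to\infty$,
$\E_+\br{x_t}$ decreases to a limit $m_+$ and $\E_-\br{x_t}$ increases
to a limit $m_-$. Every chain lies between these two. If $m_+=m_-$,
they agree at time $t$ with probability tending to one, and the Gibbs
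measure is unique. So we assume \eqref{eq:hyp} and
\[
\Delta=m_+-m_->0,
\]
and seek a contradiction. Constants implicit in $\lesssim$ and
$O(\cdot)$ depend only on $q$, $\rho$ and $\Delta$.

We use two standard tools. First, let $P$ and $Q$ be laws of a finite
word. Suppose that after each prefix both give every letter
probability at least $\rho/2$, and that their conditional means at
time $t$ differ by at most $\delta_t$. Multiplying the one-step bounds
gives $\E_Q(dP/dQ)^2\le\exp(O(\sum\delta_t^2))$. Hence
\begin{equation}\label{eq:chi}
\E_PF\le e^{O(\sum\delta_t^2)}(\E_QF^2)^{1/2},\qquad
\|P-Q\|_{TV}\lesssim\Big(\sum\delta_t^2\Big)^{1/2}.
\end{equation}
It suffices to check the hypothesis on $P$ conditionally on a larger
filtration. The second tool is the one-sided maximal inequality. If
$f_i\ge0$, the number of $i$ for which some forward average
$(f_i+\dots+f_{i+l-1})/l$ exceeds $c$ is at most $\sum_if_i/c$.

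Let $C$ be a power of two, which will tend to infinity. Let $\theta>0$
be a small constant depending only on $q$ and $\rho$, fixed in
Subsection \ref{ss:forget}. Let $D$ be a large integer independent of
$C$, fixed in Subsection \ref{ss:origin}. Put
\[
\eps^2=\frac{\theta\Delta}{8C^2},\quad J=\Big\lceil\frac4{\eps^2}\Big\rceil,
\quad L=C^{32},\quad
\log_2N_j=C^{6(J-j)+DC^2}\quad(0\le j\le J).
\]
Then $\log\log N_0$ has order $C^2\log C$. So for large $C$,
\eqref{eq:hyp} gives
\begin{equation}\label{eq:var}
\var_n(g)\le C/\sqrt n\qquad(1\le n\le N_0).
\end{equation}
This is our only use of \eqref{eq:hyp}.

Let $X$ be the chain without field, started at time $0$ from the
minimal past. For a sequence $\xi_t$ of functions of the path, write
\[
\av(\xi)=\frac1{N_0}\sum_{0\le t<N_0}\E\br{\xi_t(X)}.
\]
An {\it $n$-block} is an interval $[in,(i+1)n)$ with $i$ an integer.

\subsection{Increasing weights}

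Fix an interval $I$ and the past $x_{<I}$, and let $P$ be the law of
$x_I$ for the chain without field. Every function $F$ of $x_I$ has a
martingale expansion, valid for every word,
\begin{equation}\label{eq:exp}
F=\E_PF+\sum_{t\in I}\br{(x_t-p_t)\nabla_tF}.
\end{equation}
Here the $j$th coordinate of $\nabla_tF$ is
\[
q\big(\E_P[F\mid x_{<t},x_t=j]-\E_P[F\mid x_{<t},x_t=j-1]\big).
\]
If $F$ is increasing then $\nabla_tF\ge0$. By regularity,
\begin{equation}\label{eq:sigma}
\sigma(F)^2:=\sum_{t\in I}\E_P\br{(\nabla_tF)^2}\lesssim\Var_PF .
\end{equation}

\begin{defn}
A {\bf weight} is a sequence of vectors $R_t\ge0$, $0\le t<N_0$, where
$R_t$ is a function of $x_{[0,t)}$. It is {\bf $n$-increasing} if, for
every $n$-block $I$ and every $x_{<I}$, the sum
$\sum_{t\in I}\br{(x_t-p_t)R_t}$ is increasing in $x_I$.
\end{defn}

The same property then holds for every subinterval $[a,b)$ of an
$n$-block: take the conditional expectation given $x_{<b}$, and then
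fix $x_{<a}$.

We want a weight that is not small wherever an increasing function can
respond to a push. Given a weight $R$, an $s$-block $I$ and $x_{<I}$,
let $\pi_I$ be the least nonnegative number such that
\begin{equation}\label{eq:pi}
\sum_{t\in I}\E_P\br{\one\{R_t<\eps/2\}\nabla_tF}\le\sqrt{s\pi_I}\;\sigma(F)
\quad\text{for all increasing }F .
\end{equation}
Then $\pi_I\le1$ by Cauchy--Schwarz. Put $\pi_t=\pi_I$ for $t\in I$.

\begin{lemma}\label{lem:weight}
For some $j<J$ there is an $N_j$-increasing weight $R$ such that
$\av(R^2)\le J^2$ and, with $s=N_{j+1}$, $\av(\pi)\le\eps^2$.
\end{lemma}

\begin{proof}
Begin with $j=0$ and $R=0$. Suppose that $R$ is $N_j$-increasing and
$\av(R^2)\le j^2$, but $\av(\pi)>\eps^2$. For each $s$-block $I$ and
each $x_{<I}$, compactness gives an increasing $F_I$ with equality in
\eqref{eq:pi}. Normalize it so that $\sigma(F_I)^2=s\pi_I$. Define
$R'_t=\nabla_tF_I/\sqrt{\av(\pi)}$ for $t\in I$. This weight is
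$s$-increasing, and
\[
\av(R'^2)=1,\qquad \av(\one\{R<\eps/2\}R')=\sqrt{\av(\pi)}>\eps .
\]
The part where $R'<\eps/2$ contributes at most $\eps/2$ to the second
average. By Cauchy--Schwarz,
\[
\av(\one\{R<\eps/2\le R'\})>\eps^2/4 .
\]
Replace $R$ by $R+R'$ and $j$ by $j+1$. The inductive conditions
persist, and $\av(\one\{R\ge\eps/2\})$ grows by more than $\eps^2/4$.
This cannot happen $J$ times.
\end{proof}

From now on $R$, $\pi$ and $s$ are those of Lemma \ref{lem:weight},
and $N=N_j=s^{C^6}$.

\subsection{A good origin}\label{ss:origin}

Let $t_k=s^{C^3}L^k$, and let $K$ be the largest integer with
$t_{K+1}\le\sqrt N$. For large $C$,
\begin{equation}\label{eq:K}
K\ge\frac{C^6\log s}{3\log L}\ge C^{DC^2}.
\end{equation}

We follow the three sequences $\br{x_t}$, $\pi_t$ and $\br{R_t}$,
extended by zero outside $[0,N_0)$. Let $z$ be a multiple of $s$, and
let $1\le k\le K$. Define $\cE_k$ to be the event that, along $X$,
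their averages over $[z,z+t_{k-1})$ are respectively at most
\[
m_-+\Delta/2,\qquad \theta/C^2,\qquad 8J/\Delta .
\]
Put $\cE=\bigcap_k\cE_k$. Next, divide $[z,z+t_{k+1})$ into $L^2$
intervals of length $t_{k-1}$. Let $O_k(x)$ be the largest difference
between the averages, along $x$, of one of the three sequences over
two of these intervals.

\begin{lemma}\label{lem:origin}
There is a $z$ such that $[z,z+t_{K+1})$ lies in one $N$-block of
$[0,N_0)$, $\prob(\cE)\ge\Delta/8$, and
$\sum_k\E O_k(X)^2\lesssim L^4J^2$.
\end{lemma}

\begin{proof}
Choose $z$ uniformly among the multiples of $s$ in $[0,N_0)$. The
first condition fails for a fraction at most $N^{-1/2}$ of the choices.

The sequence $\zeta_t=\br{x_t}+C^2\pi_t/\theta+\Delta\br{R_t}/(8J)$
has $\av(\zeta)\le m_-+\Delta/4$. Apply the maximal inequality to its
$s$-block averages, at the level $m_-+\Delta/2\le1$. It shows that the
mean of $\prob(\cE)$ over $z$ is at least $\Delta/4$. So the second
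condition holds for a fraction at least $\Delta/8$ of the choices.

For $f\in\ell^2(\Z)$, let $d_lf(i)$ be the average of $f$ over
$[i+l,i+2l)$ minus its average over $[i,i+l)$. The Fourier multiplier
of $d_l$ has modulus at most $\min(l|\omega|,2\pi/(l|\omega|))$ on
$[-\pi,\pi]$. By Plancherel's theorem,
$\sum_l\|d_lf\|_2^2\lesssim\|f\|_2^2$, where $l$ runs over the powers
of two. Apply this to the $s$-block averages of the three sequences.
Each difference in the definition of $O_k$ is a sum of fewer than
$L^2$ values of $d_lf$ with $l=t_{k-1}/s$. Hence the mean of
$\sum_k\E O_k(X)^2$ over $z$ is $O(L^4J^2)$. Markov's inequality
finishes the proof.
\end{proof}

Fix such a $z$ and {\it relabel time so that $z=0$}.

Let $H=c_1C^2\log C$. We choose $c_1$ so that $e^{H/2}\ge5L$, and so
that the factor $e^{O(\sum\delta_t^2)}$ in \eqref{eq:chi} is at most
$e^{H/2}$ whenever
\begin{equation}\label{eq:push}
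\delta_t\le\frac{4C}{\sqrt t}\,\one\{t_{k-1}\le t<t_{k+1}\}.
\end{equation}
Put $e_k=e^H(\E O_k(X)^2)^{1/2}$. By \eqref{eq:chi}, if a process $X'$
agrees with $X$ before $t_{k-1}$ and then uses means within
\eqref{eq:push} of $p_t(X')$, then
\begin{equation}\label{eq:flat}
\E O_k(X')\le e_k .
\end{equation}
Lemma \ref{lem:origin} gives
$K^{-1}\sum_ke_k\lesssim e^HL^2J/\sqrt K$. By \eqref{eq:K}, we can fix
$D$ so that this is at most $C^{-14}$ for large $C$. Then
\begin{equation}\label{eq:eta}
\eta_k:=C^{-5}+C^9e_k\quad\text{satisfies}\quad
\frac1K\sum_{k=1}^K\eta_k\le2C^{-5}.
\end{equation}

\subsection{Forgetting a push}\label{ss:forget}

Let $h_t=2C\,2^{-i/2}$ for $2^i\le t<2^{i+1}$, so that
$2C/\sqrt t\le h_t\le3C/\sqrt t$. Fix $1\le k\le K$ and
$\iota\in\{0,1\}$, and abbreviate
\[
a=t_{k-1},\qquad b=t_k,\qquad n=t_{k+1}.
\]
We compare two processes $A$ and $Y$, both equal to $X$ before time
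$a$. On $[a,b)$ the process $A$ has field $h$ and $Y$ has no field. On
$[b,n)$ both have field $\iota h$. For a set $\cD$ of words on
$[n/2,n)$, we write $x\in\cD$ to mean $x_{[n/2,n)}\in\cD$.

\begin{lemma}\label{lem:forget}
Let $\cD$ be an $\cF_b$-measurable random decreasing set of words on
$[n/2,n)$. If $\prob(A\in\cD)\le C^{-20}$, then
$\prob(Y\in\cD,\ \cE_k)\lesssim\eta_k$.
\end{lemma}

The proof uses a third process $B$, which tries to catch up with $A$
by means of a very small extra push $\kappa=C^{-5}/\sqrt n$. It equals
$Y$ before time $b$, and on $[b,n)$ it uses the means
\[
\beta_t=\min\big(p_t(B)+\kappa,\ p_t(A)\big)+\iota h_t .
\]
Then $B\le A$, and so $\varphi_t:=\beta_t-p_t(B)-\iota h_t$ lies
between $0$ and $\kappa$. By \eqref{eq:chi}, the conditional laws of
$B$ and $Y$ given $\cF_b$ are at total variation distance $O(C^{-5})$.
It is therefore enough to prove Lemma \ref{lem:forget} with $B$ in
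place of $Y$.

Define
\[
G_t=\one\{p_t(A)-p_t(B)>\kappa\},\qquad
\nu_t=\br{G_t\,\one\{R_t(B)\ge\eps/2\}} .
\]
Thus $G_t$ records where $B$ fails to catch up. For an $s$-block
$I\subset[n/4,n)$, let
\[
\omega_I=\frac1s\,\E\Big[\sum_{t\in I}\nu_t\ \Big|\ \cF_{\min I}\Big]
+\pi_I(B)+\frac1s .
\]
Put $\omega_I=0$ for all other $s$-blocks. Let $\Omega$ be the event
that $\sum_I\omega_I\le4\theta n/(C^2s)$.

\begin{lemma}\label{lem:sparse}
$\prob(\cE_k\setminus\Omega)\lesssim\eta_k$.
\end{lemma}

\begin{proof}
The function $\Phi(x)=\sum_{t\in[a,n)}\br{(x_t-p_t(x))R_t(x)}$ is
increasing in $x_{[a,n)}$, because $[a,n)$ lies in an $N$-block. Hence
$\Phi(B)\le\Phi(A)$. Taking expectations on $\cE_k\in\cF_a$ gives
\[
\E\Big[\sum_{t=b}^{n-1}\br{\varphi_tR_t(B)};\cE_k\Big]\le
\E\Big[\sum_{t=a}^{b-1}h_t\br{R_t(A)}
+\iota\sum_{t=b}^{n-1}h_t\br{R_t(A)-R_t(B)};\cE_k\Big].
\]
The field $h$ is constant on each $a$-block in $[a,n)$. The averages
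of $\br{R_t(A)}$ and $\br{R_t(B)}$ over such a block are within
$O_k(A)$ and $O_k(B)$, respectively, of their common average over
$[0,a)$. On $\cE_k$ that average is at most $8J/\Delta$. By
\eqref{eq:flat}, the right side is $O(CJ\sqrt b+Ce_k\sqrt n)$.

On the left, $\br{\varphi_tR_t(B)}\ge\kappa\eps\nu_t/2$. Therefore
\[
\frac1n\,\E\Big[\sum_{t=b}^{n-1}\nu_t;\cE_k\Big]
\lesssim\frac{C^6}{\eps}\Big(\frac J{\sqrt L}+e_k\Big)
\lesssim C^{-7}+C^7e_k=\frac{\eta_k}{C^2}.
\]
By Markov's inequality, the first terms of the $\omega_I$ sum to at
most $\theta n/(C^2s)$, outside a subset of $\cE_k$ of probability
$O(\eta_k)$. On $\cE_k$ the second terms sum to at most
$2\theta n/(C^2s)$ unless $O_k(B)>\theta/C^2$, which has probability
$O(C^2e_k)$. Finally, $1/s\le\theta/C^2$.
\end{proof}

For a multiple $u$ of $s$ in $[n/4,n/2)$, let $B^u$ be the path that
equals $A$ before time $u$ and equals $B$ from time $u$ on. The next
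lemma improves \eqref{eq:chi}, for decreasing functions, by a factor
$\omega_I$ in the exponent.

\begin{lemma}\label{lem:block}
Let $\tau\ge s^4$, and let $I\subset[u+\tau,n)$ be an $s$-block.
Condition on $\cF_{\min I}$. Let $Q$ be the law on $\cA^I$ of the
chain with field $\iota h$ and past $B^u_{<I}$. Then for every
decreasing $F\ge0$ on $\cA^I$,
\[
\E F(B_I)\le\exp\Big(\frac{c_0C^2s\,\omega_I}{\tau}\Big)(\E_QF^2)^{1/2},
\]
where $c_0\ge1$ depends only on $q$ and $\rho$.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $q$ and $\rho$. Let $P$ be
the law on $\cA^I$ of the chain with no field and past $B_{<I}$. Write
$p_t$ and $p'_t$ for the conditional means of $P$ and $Q$, viewed as
functions of the word, and put $v=C/\sqrt\tau$. By $B\le B^u$ and
\eqref{eq:var}, we have $0\le p'_t-p_t\le7v$. Also
$0\le\beta_t-p_t(B)\le7v$. Since $sv\le C/s$ is small, both $Q$ and
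the law of $B_I$ have density $1+O(sv)$ with respect to $P$.

Let $f=-F$, which is increasing. Expand it by \eqref{eq:exp} and use
the density bounds:
\begin{align*}
\E_Qf-\E f(B_I)
&=\sum_t\E_Q\br{(p'_t-p_t)\nabla_tf}-\sum_t\E\br{(\beta_t-p_t)\nabla_tf}\\
&\le\sum_t\E\br{(p'_t-\beta_t)\nabla_tf}+O(sv^2)\sqrt s\,\sigma(f).
\end{align*}
Under $\E$, functions of the word are evaluated at $B_I$.

Along $B$ we have $p'_t=p_t(B^u)+\iota h_t$, and we claim that
$p'_t-\beta_t\le vG_t$. In a coordinate where $G_t=0$, we have
$\beta_t=p_t(A)+\iota h_t\ge p'_t$, because $B^u\le A$. In the other
coordinates, $p'_t-\beta_t\le p_t(B^u)-p_t(B)\le v$.

Now split $G_t$ according to whether $R_t(B)\ge\eps/2$. Use
Cauchy--Schwarz where it is, and \eqref{eq:pi} where it is not. With
the density bounds, this gives
\[
\sum_t\E\br{G_t\nabla_tf}\lesssim\sqrt{s\omega_I}\;\sigma(f).
\]
Furthermore $sv\le s^{-1/2}\le\sqrt{\omega_I}$, and
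$\sigma(f)^2\lesssim\Var_PF\lesssim\Var_QF$ by \eqref{eq:sigma}. So
there is $\gamma\lesssim v\sqrt{s\omega_I}$ with
\[
\E F(B_I)\le\E_QF+\gamma\sqrt{\Var_QF}
\le\sqrt{1+\gamma^2}\,(\E_QF^2)^{1/2}. \qedhere
\]
\end{proof}

We now fix $\theta=1/(1280c_0)$.

\begin{proof}[Proof of Lemma \ref{lem:forget}]
Call $u$ {\it good} if all forward averages of the $\omega_I$,
starting from the block at $u$, are at most $1/(40c_0C^2)$. On
$\Omega$, the maximal inequality shows that at most $n/(8s)$ of the
$n/(4s)$ choices of $u$ fail to be good. By Lemma \ref{lem:sparse}, it
suffices to prove that
\begin{equation}\label{eq:goal}
\text{the mean over $u$ of }\ \prob(B\in\cD,\ u\text{ good})\ \text{ is }O(C^{-5}).
\end{equation}

Write $\E^\iota$ for expectation under the chain with field $\iota h$,
with $\cD$ held fixed. For $b\le t\le n$ let
$W_t(x)=\E^\iota[\one_\cD\mid x_{<t}]$. This function is decreasing,
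and $W_t(A)$ is a martingale with mean and variance at most $C^{-20}$.
Put $w=W_u(A)$. We will show that $W_t(B^u)$, which starts at $w$,
stays close to $w$ from above.

Let $\tau_i=2^{i-1}s^4$, $u_0=u$, and $u_i=\min(u+\tau_i,n)$ for
$1\le i\le l$, where $\tau_l=n$. Define
\[
S_i=\big(W_{u_i}(B^u)-w\big)_+,\qquad
d_i=\E\big[\,|W_{u_{i+1}}(A)-w|\ \big|\ \cF_{u_i}\big].
\]
Thus $S_0=0$ and $S_l=(\one\{B\in\cD\}-w)_+$. Each $s$-block lies in
$[u,u_{i+1})$ for at most $\tau_{i+1}/s$ choices of $u$. By the
orthogonality of martingale increments and Jensen's inequality,
\begin{equation}\label{eq:d}
\text{the mean over $u$ of }\ \E\sqrt{d_i}\ \text{ is at most }
C^{-5}(4\tau_{i+1}/n)^{1/4}.
\end{equation}

For $u_i\le t\le u_{i+1}$, with $w$ also held fixed, let
\[
V_t=\E^\iota\big[(W_{u_{i+1}}-w)_+\mid x_{<t}=B^u_{<t}\big].
\]
Then $V_{u_{i+1}}=S_{i+1}$. The function $(w-W_{u_{i+1}})_+$ is
increasing and $B^u\le A$, so
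\[
V_{u_i}=W_{u_i}(B^u)-w+\E^\iota\big[(w-W_{u_{i+1}})_+\mid x_{<u_i}=B^u_{<u_i}\big]
\le S_i+d_i .
\]

For $i=0$ we use \eqref{eq:chi} with $\delta_t=\var_{t-u}(g)+\kappa$.
It gives
\[
\E\sqrt{S_1}\le s^{O(C^2)}\E\sqrt{d_0}.
\]
For $i\ge1$ we apply Lemma \ref{lem:block} to the successive
$s$-blocks of $[u_i,u_{i+1})$. In each block, $F$ is $\sqrt V$ at the
end of the block, as a function of the letters in the block. Since
$\omega_I$ is $\cF_{\min I}$-measurable, we obtain
\[
\E\big[e^{-\Gamma_i}\sqrt{S_{i+1}}\ \big|\ \cF_{u_i}\big]\le\sqrt{S_i}+\sqrt{d_i},
\qquad
\Gamma_i=\frac{c_0C^2s}{\tau_i}\sum_{I\subset[u_i,u_{i+1})}\omega_I .
\]
If $u$ is good, then $\Gamma_i\le1/20$ for all $i\ge1$. Let
\[
\mu_i=\E\big[\sqrt{S_i};\ \Gamma_1,\dots,\Gamma_{i-1}\le1/20\big].
\]
Then $\mu_{i+1}\le e^{1/20}(\mu_i+\E\sqrt{d_i})$. By \eqref{eq:d}, the
mean over $u$ of $\mu_l$ is at most a constant times
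\[
C^{-5}\Big(e^{l/20}s^{O(C^2)}n^{-1/4}
+\sum_{i=1}^{l-1}\big(e^{1/20}2^{-1/4}\big)^{l-i}\Big).
\]
The sum is bounded, as $e^{1/20}<2^{1/4}$. So is the first term, as
$e^{l/20}\le n^{1/12}$ and $n\ge s^{C^3}$. Finally,
\[
\prob(B\in\cD,\ u\text{ good})\le\prob(w>1/2)+\sqrt2\,\mu_l
\le2C^{-20}+\sqrt2\,\mu_l ,
\]
which proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}

We measure how far a past $y$ is from the maximal one by
\[
\Psi(y)=\sum_{t\ge0}\lambda^t\big(\E_+\br{x_t}-\E_y\br{x_t}\big),
\qquad\lambda=2^{-1/N_0}.
\]
Every term is nonnegative, and $\Psi$ is decreasing. Split the series
$\sum\lambda^t\E_y\br{x_t}$ at time $m\le N_0$. The Markov property
gives $\lambda^m\E_y\Psi(x_{<m})\le\Psi(y)+m$, and hence
\begin{equation}\label{eq:Psi}
\E_y\Psi(x_{<m})\le2\Psi(y)+2m .
\end{equation}

For a path $x$, let $x^{(k)}$ be the past, seen from time $t_k$, that
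agrees with $x$ on $[t_k/2,t_k)$ and is maximal before. Put
\[
r_k(x)=t_k+\Psi(x^{(k)}).
\]
This is a decreasing function of $x_{[t_k/2,t_k)}$. Let $Y^k$ equal $X$
before $t_{k-1}$ and have field $h$ on $[t_{k-1},t_k)$. Define
\[
r_k^0=r_k(X),\qquad r_k^1=r_k(Y^k),\qquad\text{so that}\quad
t_k\le r_k^1\le r_k^0 .
\]
The lower bound $t_k$ grows by a factor $C^{32}$ at each step. We show
that $r_k^1$ usually grows more slowly.

\begin{defn}
Step $k$ {\bf succeeds} if $r^1_{k+1}\le C^{21}r^1_k$ and
$r^0_{k+1}\le e^{3H}r^1_k$.
\end{defn}

\begin{lemma}\label{lem:step}
Let $\ell_k=\log^+(r^0_{k+1}/r^0_k)$. For $1\le k\le K$,
\[
\E\ell_k^2\lesssim H^2,\qquad
\prob(\text{step $k$ fails},\ \cE)\lesssim\eta_k .
\]
Moreover $\E\log r^0_1\lesssim C^5\log s$.
\end{lemma}

\begin{proof}
We keep the notation of Subsection \ref{ss:forget}. Let $Z$ be the
chain without field, started at time $b$ from a past $x^{(k)}$. Since
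$Z^{(k+1)}\ge Z_{<n}$, inequality \eqref{eq:Psi} gives
\begin{equation}\label{eq:Z}
\E r_{k+1}(Z)\le2r_k(x)+3n\le5L\,r_k(x).
\end{equation}
For a given word after time $b$, replacing the past $x^{(k)}$ by
$x_{<b}$ changes the mean at time $t$ by at most
\begin{equation}\label{eq:dom}
\var_{t-b/2}(g)\le h_t .
\end{equation}
Let $Z'$ be the chain without field that continues $x_{<b}$ itself.
Then \eqref{eq:chi}, \eqref{eq:Z} and \eqref{eq:dom} imply
\begin{equation}\label{eq:crude}
\E\sqrt{r_{k+1}(Z')}\le e^H\sqrt{r_k(x)}.
\end{equation}

With $x=X$, this gives $\E e^{\ell_k/2}\le1+e^H$, so
$\E\ell_k^2\lesssim H^2$. In the same way, compare $X$ on $[0,t_1)$
with the chain started from the maximal past. By \eqref{eq:chi} and
\eqref{eq:Psi}, $\E\sqrt{r^0_1}\le t_1^{O(C^2)}$. The last assertion
follows from Jensen's inequality.

It remains to check the two conditions for success. Note that
$r_k(A)=r_k^1$ for both values of $\iota$.

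Take $\iota=0$, so that $Y=X$. Let
$\cD=\{r_{k+1}>e^{3H}r^1_k\}$. By \eqref{eq:crude} with $x=A$,
$\prob(A\in\cD)\le e^{-H/2}\le C^{-20}$. Lemma \ref{lem:forget} shows
that the second condition fails on $\cE$ with probability $O(\eta_k)$.

Now take $\iota=1$, so that $Y=Y^{k+1}$, and start $Z$ from
$A^{(k)}$. By \eqref{eq:dom} and induction on time, $Z\le A$ on
$[b,n)$. This has two consequences. First, by \eqref{eq:Z},
\[
\E[r_{k+1}(A)\mid\cF_b]\le2r_k^1+3n .
\]
So Lemma \ref{lem:forget} applies to
$\cD=\{r_{k+1}>C^{20}(2r_k^1+3n)\}$. Outside a subset of $\cE$ of
probability $O(\eta_k)$, we get
\begin{equation}\label{eq:slow}
r^1_{k+1}\le C^{20}(2r^1_k+3n).
\end{equation}
Second, on $\cE_k$,
\[
\Psi(A^{(k)})\ge\frac12\sum_{t=b}^{n-1}\big(m_+-\E[\br{A_t}\mid\cF_b]\big)
\ge\frac{n-b}2\Big(\frac\Delta2-\E[O_k(A)\mid\cF_b]\Big).
\]
By \eqref{eq:flat}, the last conditional expectation exceeds
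$\Delta/4$ with probability $O(e_k)$. When it does not, we have
$n\lesssim r^1_k$. Then \eqref{eq:slow} gives the first condition, for
large $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Put $\hat r_k=r_k^1$ if step $k$ succeeds and $\hat r_k=r_k^0$ if it
fails, and put $\hat r_{K+1}=r^1_{K+1}$. There are three cases.
\begin{enumerate}
\item If step $k$ fails, then
$\hat r_{k+1}\le r^0_{k+1}\le e^{\ell_k}\hat r_k$.
\item If step $k$ succeeds and step $k+1\le K$ fails, then
$\hat r_{k+1}\le e^{3H}\hat r_k$.
\item Otherwise $\hat r_{k+1}\le C^{21}\hat r_k$.
\end{enumerate}
Since $\hat r_{K+1}\ge t_{K+1}\ge C^{32K}$ and $\hat r_1\le r_1^0$, it
follows that
\[
32K\log C\le\log r^0_1+21K\log C+\sum_{k\text{ fails}}(3H+\ell_k).
\]
Take expectations on $\cE$, which has probability at least $\Delta/8$,
and divide by $K$. By Lemma \ref{lem:step}, Cauchy--Schwarz,
\eqref{eq:K} and \eqref{eq:eta},
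\[
\log C\lesssim\frac{C^5\log s}K+\frac HK\sum_{k=1}^K\sqrt{\eta_k}
\lesssim\frac{\log C}{C}+\frac{\log C}{\sqrt C}.
\]
This is false for large $C$. Hence $m_+=m_-$, and the Gibbs measure is
unique.
\end{proof}

\section{An open problem}

Theorem \ref{thm:main} determines the power of $\log\log n$ at the
threshold, but its two parts differ by a factor
$\sqrt{\log\log\log n}$. This factor enters the uniqueness proof
because $L$ and $\log N_j/\log N_{j+1}$ are powers of $C$ rather than
constants. We expect that the example has the optimal order.

\begin{question}
Does every regular monotone specification with
$\var_n(g)=o(\sqrt{\log\log n/n})$ have a unique Gibbs measure?
\end{question}

\end{document}
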